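\documentclass[12pt,reqno]{amsart}
\usepackage{fullpage,amssymb}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}{Problem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\defin}[1]{\emph{\textbf{#1}}}

\begin{document}
\title{Conformal maps and computability: computing the universal integral means spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study whether the universal integral means spectrum $B(t)$ of bounded univalent functions can be approximated by an algorithm. We prove that, for every complex $t$, the largest integral mean on the circle of radius $r$ is comparable to $(1-r)^{-B(t)}$. Thus the extremal growth is already visible at each fixed scale. An effective form of this estimate shows that $B$ is a computable function, and in particular that the Carleson--Jones constant $\gamma=B(1)$ is a computable number. As a further consequence, the largest $n$-th coefficient, both for bounded univalent functions and in the class $\Sigma$, is comparable to $n^{\gamma-1}$ for every $n$.
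\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Many extremal problems about conformal maps are expected to have fractal solutions. Their answers are exponents, defined by a limit over small scales followed by a supremum over all domains, and few of them are known exactly. It is then natural to ask whether they can at least be approximated with a guaranteed error.

Several of these problems are encoded in one function. Let $S$ be the class of univalent functions $\varphi(w)=w+a_2w^2+\dots$ on the unit disc $\D$. For $t\in\C$ put
\begin{equation}\label{def}
\beta_\varphi(t)=\limsup_{r\to1}\frac{\log\int_0^{2\pi}|\varphi'(re^{i\theta})^t|\,d\theta}{\log\frac1{1-r}},
\qquad
B(t)=\sup\{\beta_\varphi(t):\varphi\in S\text{ bounded}\}.
\end{equation}
The function $B$ is the \emph{universal integral means spectrum} (see \cite{Pom92,Mak98,BS05}, and \cite{Bin97} for complex $t$). Carleson and Jones \cite{CJ92} showed that $\gamma=B(1)$ governs the classical coefficient problem: the largest possible $n$-th coefficient is $n^{\gamma-1+o(1)}$. This holds for bounded univalent functions and for the class $\Sigma$ of univalent functions $\zeta+b_0+b_1\zeta^{-1}+\dots$ on $\{|\zeta|>1\}$. They conjectured that $\gamma=1/4$, and Kraetzer \cite{Kra96} later proposed a formula for all real $t$. To our knowledge the value of $\gamma$ is still unknown.

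The literature approaches $B$ from two sides. Lower bounds come from self-similar examples. The fractal approximation of \cite{CJ92,Mak98} and the random snowflakes of Beliaev and Smirnov \cite{BS10} show that such examples come arbitrarily close to $B(t)$, and \cite{BS10} obtains $\gamma>0.23$ in this way. These results do not tell us when to stop looking for better examples. Upper bounds come from analytic inequalities, such as the area estimates of Hedenmalm and Shimorin \cite{HS05}, which give $\gamma<0.46$ (see \cite{UB26} for recent work on universal bounds). We know of no earlier procedure whose upper bounds are proved to converge to $\gamma$. The computability of harmonic measure for one given domain has been studied, e.g.\ in \cite{BGRY20}, but it concerns neither the limit nor the supremum in \eqref{def}.

The difficulty is that the extremal behavior might appear only at very small scales, with no bound on how small. To make this precise, let $S_2=\{\varphi\in S:|\varphi|\le2\}$ and consider the extremal problem at one radius:
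\[
M_t(r,\varphi)=\frac1{2\pi}\int_0^{2\pi}\Bigl|\Bigl(\frac{w\varphi'(w)}{\varphi(w)}\Bigr)^{t}\Bigr|\,d\theta\quad(w=re^{i\theta}),
\qquad I_t(r)=\max_{\varphi\in S_2}M_t(r,\varphi).
\]
For real $t$ and $\varphi\in S_2$, $M_t$ is comparable to the mean of $|\varphi'|^t$. The questions we address are the following.

\begin{problem}\label{pb}\mbox{}
\begin{enumerate}
\item[\textbf{a)}] How close is $I_t(r)$ to $(1-r)^{-B(t)}$?
\item[\textbf{b)}] Is there an algorithm which approximates $B(t)$ to any prescribed accuracy?
\end{enumerate}
\end{problem}

The first question has the sharpest possible answer (see Theorem \ref{main}).

\medskip
\noindent\textbf{Theorem A.} \emph{For every $t\in\C$ there are $c_t,C_t>0$ such that}
\[
c_t\,(1-r)^{-B(t)}\le I_t(r)\le C_t\,(1-r)^{-B(t)}\qquad(1/2\le r<1).
\]

The upper bound follows from the construction of \cite{CJ92,BS10}, and we include a proof to keep track of the constants. The lower bound is the new part. It requires cutting a bounded map into pieces which, after rescaling, are again bounded. Rescaling alone only gives maps in $S$, and this loses the answer: for real $t$ the spectrum of $S$ is $\max\{B(t),3t-1\}$ \cite{Mak98}, which equals $2$ at $t=1$. We cut each path towards the boundary only at points after which the image never becomes wider. The pieces that cannot be compared with a bounded map then turn out to be rare, by an area argument.

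The proof is effective, and this settles the second question (see Theorem \ref{comp}).

\medskip
\noindent\textbf{Theorem B.} \emph{The function $B:\C\to\mathbb R$ is computable. In particular, $\gamma$ is a computable real number.}
\medskip

The statement is uniform: one algorithm works for all $t$, and it produces upper as well as lower bounds. It is far too slow to improve the known numerical estimates, and we do not determine the value of $\gamma$.

Theorem A also removes the error term from the result of Carleson and Jones (see Theorem \ref{coef}).

\medskip
\noindent\textbf{Theorem C.} \emph{Both $\max_{S_2}|a_n|$ and $\sup_{\Sigma}|b_n|$ lie between $c\,n^{\gamma-1}$ and $C\,n^{\gamma-1}$ for all $n\ge2$, where $c,C>0$ are absolute constants.}

\subsection{Plan of the paper}
Section \ref{s2} collects what we need from computable analysis and from the theory of univalent functions. In section \ref{s3} we show that $I_t(r)$ is computable and bound it from above. Section \ref{s4} contains the lower bound. In section \ref{s5} we deduce the three theorems.

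\section{Preliminaries}\label{s2}

\subsection{Computability}\label{s21}
A real number is \defin{upper (lower) semi-computable} if an algorithm lists the rationals above (below) it, and \defin{computable} if it is both. A function on $\C$ is computable if an algorithm, given arbitrarily good approximations of the argument, returns the value to any requested accuracy.

In a computable metric space, a set is \defin{recursively open} if it is the union of an algorithmically listed family of basic balls. A compact set is \defin{recursively compact} if its finite covers by basic balls can be listed. We use the following facts, in the form given by Galatolo, Hoyrup and Rojas \cite[\S\S2.6--2.7]{GHR11}. They hold uniformly in the data.
\begin{enumerate}
\item[(i)] A complete space in which finite $2^{-n}$-nets can be computed is recursively compact.
\item[(ii)] Removing a recursively open set from a recursively compact set leaves a recursively compact set.
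\item[(iii)] If a real function is computable on a recursively compact set, then its maximum on that set is upper semi-computable.
\end{enumerate}

\subsection{Univalent functions}
Throughout, $C$ and $c$ are positive \emph{absolute} constants which may change from line to line, and $\tau$ is any integer with $\tau\ge1+|t|$. We write $\HH$ for the upper half-plane. The facts below are in \cite{Dur83,Pom92}.

Koebe's theorems say that, for $F$ univalent on $\HH$, the function $\log F'$ is $C$-Lipschitz for the hyperbolic metric, and that the image of a disc $D(z,\delta)\subset\HH$ contains $D(F(z),\delta|F'(z)|/4)$. For $\varphi\in S$ put
\[
\Lambda_\varphi(w)=\log\frac{w\varphi'(w)}{\varphi(w)},\qquad\Lambda_\varphi(0)=0 .
\]
This function is $C$-Lipschitz for the hyperbolic metric of $\D$. We refer to both Lipschitz bounds as \emph{distortion}. Also $|\varphi(w)/w|\ge1/4$, and $|\varphi(w)/w|\le2$ if $\varphi\in S_2$.

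We also use two inequalities of Grunsky. For $f\in S$, $|\zeta|=r$ and $R=\log\frac{1+r}{1-r}$,
\begin{equation}\label{gru}
\Bigl|\log\frac{f(\zeta)}{\zeta}+\log(1-r^2)\Bigr|\le R,\qquad|\Lambda_f(\zeta)|\le R .
\end{equation}
They will be combined with the elementary remark that, for $h\ge0$,
\begin{equation}\label{elem}
|\xi|\le R\ \text{ and }\ \re\xi\ge R-h\quad\Longrightarrow\quad(\im\xi)^2\le2Rh .
\end{equation}

\subsection{Integral means}
If $\varphi\in S$ is bounded, then $\log(\varphi(w)/w)$ has bounded real part. By \eqref{gru} and \eqref{elem}, its imaginary part is $O(\sqrt R)$ as $r\to1$. Hence the integral in \eqref{def} may be replaced by $M_t(r,\varphi)$.

For an integer $q\ge1$, the function $\varphi_q(w)=w\,(\varphi(w^q)/w^q)^{1/q}$ belongs to $S$, and
\begin{equation}\label{sym}
\sup|\varphi_q|=(\sup|\varphi|)^{1/q},\qquad M_t(r,\varphi_q)=M_t(r^q,\varphi).
\end{equation}
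So $B(t)=\sup_{S_2}\beta_\varphi(t)$. The same formula shows that the bound $2$ in Theorem A can be replaced by any number greater than $1$.

The \defin{lift} of $\varphi\in S$ is
\[
F(z)=z+\frac1{2\pi i}\log\frac{\varphi(w)}{w},\qquad w=e^{2\pi iz}.
\]
It is univalent on $\HH$, commutes with $z\mapsto z+1$, and satisfies $\log F'(z)=\Lambda_\varphi(w)$. Therefore
\[
m_t(y,F):=\int_0^1|F'(x+iy)^t|\,dx=M_t(e^{-2\pi y},\varphi).
\]
For $\varphi\in S_2$ we have
\begin{equation}\label{lift}
|\im F(z)-\im z|\le\tfrac14\ \text{ on }\HH,\qquad|F(z)-z|+|\log F'(z)|\le Ce^{-2\pi\im z}\ \text{ if }\im z\ge1 .
\end{equation}
By distortion, changing $y$ by a bounded factor changes $m_t(y,F)$ by a factor at most $e^{C\tau}$. In particular $0\le B(t)\le C\tau$, and it is enough to consider $y=2^{-n}$. We fix the notation
\[
J_n=I_t\bigl(e^{-2\pi2^{-n}}\bigr),\qquad Z_n=2^{n(1-\re t)}J_n,\qquad P=B(t)+1-\re t,
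\]
\[
Y_n=2^{-nB(t)}J_n=2^{-nP}Z_n .
\]
Theorem A states that $Y_n$ stays away from $0$ and $\infty$. Distortion gives
\begin{equation}\label{step}
Y_0\le e^{C\tau},\qquad Y_{n+1}\ge e^{-C\tau}Y_n .
\end{equation}

\section{Extremal means at a fixed scale}\label{s3}

\subsection{Computing the maximum}

\begin{proposition}\label{Jcomp}
The number $J_n$ is computable, uniformly in $n$ and $t$.
\end{proposition}

\begin{proof}
Let $X$ be the space of series $w+\sum_{k\ge2}a_kw^k$ with $|a_k|\le2$, with the metric $\sup_k2^{-k}|a_k-a_k'|$. It contains $S_2$ and is recursively compact by (i). The values of such a series and of its derivatives in $\D$ are computable.

A series $\varphi\in X$ lies outside $S_2$ exactly in the following two cases. Either $|\varphi(w)|>2$ at a rational point $w$. Or there are a rational point $b$ and two disjoint closed rational discs in $\D$ such that $\varphi-b$ has no zero on either boundary circle and has positive winding number on both. (If $\varphi$ is not injective, such data exist by the open mapping theorem.) Each case can be confirmed by a finite computation. By (ii), $S_2$ is recursively compact.

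On $S_2$ the functions $\varphi'$ and $\varphi(w)/w$ have no zeros, so $\Lambda_\varphi$ and $M_t(r,\varphi)$ are computable there. By (iii), $J_n$ is upper semi-computable.

If $\varphi\in S_2$ and $\rho<1$, then $\varphi(\rho w)/\rho$ is univalent near $\overline\D$, and has modulus less than $2$ on $\overline\D$ by the Schwarz lemma. So polynomials in $S_2$ with Gaussian rational coefficients are dense in $S_2$. They can be listed, since membership is decidable by Tarski's theorem. Hence $J_n$ is also lower semi-computable.
\end{proof}

\subsection{The upper bound}
The next construction is a version of the snowflakes of \cite{CJ92,BS10}. As in \cite{BS10}, we average over translations.

\begin{proposition}\label{upper}
For every $n\ge1$ there is a bounded $\varphi_*\in S$ with
$\beta_{\varphi_*}(t)\ge(\log_2J_n-C\tau)/n$. In particular $Y_n\le e^{C\tau}$.
\end{proposition}

\begin{proof}
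Put $N=2^n$, and let $F$ be the lift of a function in $S_2$ with $m_t(1/N,F)=J_n$. For numbers $\theta_k\in[0,N^{-k}]$ to be chosen, set
\[
\psi_k(z)=\theta_k+N^{-k}\bigl(F(N^kz)+i\bigr),\qquad\Phi_0=\mathrm{id},\qquad\Phi_{k+1}=\Phi_k\circ\psi_k .
\]
By \eqref{lift}, $\im\psi_k(z)\ge\im z$. So each $\Phi_k$ is a univalent self-map of $\HH$ commuting with $z\mapsto z+1$. Logarithms of derivatives are normalized to vanish at $i\infty$. Let $\mu_k=m_t(N^{-k},\Phi_k)$. With $z=x+iN^{-k-1}$ we have
\[
\mu_{k+1}=\int_0^1|\Phi_k'(\psi_k(z))^t|\,|F'(N^kz)^t|\,dx .
\]
As a function of $\theta_k\in\mathbb R$, this has period $N^{-k}$. Its average over $\theta_k\in[0,1]$ is
\[
\int_0^1m_t(\im\psi_k(z),\Phi_k)\,|F'(N^kz)^t|\,dx\ \ge\ e^{-C\tau}\mu_kJ_n,
\]
because $N^k\im\psi_k(z)\in[1/2,2]$. We can therefore choose the $\theta_k$ successively so that $\mu_k\ge(e^{-C\tau}J_n)^k$.

Let $l>k$, $T=\psi_k\circ\dots\circ\psi_{l-1}$ and $\im z\ge N^{-k}$. Summing the estimates \eqref{lift} over the factors gives $|T(z)-z|\le CN^{-k}$ and $|\log T'(z)|\le C$. Since $\Phi_l=\Phi_k\circ T$, distortion yields
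\[
|\log\Phi_l'(z)-\log\Phi_k'(z)|\le C\qquad(\im z=N^{-k}).
\]
The case $k=0$ of the bound on $T$ shows that a subsequence of $(\Phi_l)$ converges to a univalent map $\Phi:\HH\to\HH$. This map commutes with $z\mapsto z+1$, and $\Phi(z)-z$ is bounded on $\{\im z\ge1\}$. Moreover $m_t(N^{-k},\Phi)\ge e^{-C\tau}\mu_k$ for all $k$.

The formula $e^{2\pi iz}\mapsto e^{2\pi i\Phi(z)}$ defines a univalent self-map of $\D$ fixing $0$. Dividing it by its derivative at $0$ gives a bounded $\varphi_*\in S$ with $\Lambda_{\varphi_*}(e^{2\pi iz})=\log\Phi'(z)$. The bound on $\beta_{\varphi_*}(t)$ follows.
\end{proof}

\subsection{A simple example}

\begin{lemma}\label{lake}
For all $n\ge1$ we have $Z_n\ge e^{-C\tau}$. Consequently $P\ge0$.
\end{lemma}

\begin{proof}
Let $\delta=2^{-n}$, $\rho=1-\delta$ and $g(w)=w+\delta w/(1-\rho w)$. Then
\[
\frac{g(w)-g(w')}{w-w'}=1+\frac{\delta}{(1-\rho w)(1-\rho w')}\ne0,
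\]
since a product of two numbers with positive real part is never negative. Also $|g|\le2$, so $\varphi=g/(1+\delta)\in S_2$. The function $\Lambda_\varphi$ is real on $[0,1)$, and $\Lambda_\varphi(\rho)=\log(1/\delta)+O(1)$. Integrating over an arc of length $\delta$ and using distortion gives $J_n\ge e^{-C\tau}\delta^{1-\re t}$. Finally, $Z_n\le e^{C\tau}2^{nP}$ by Proposition \ref{upper}, so $P\ge0$.
\end{proof}

\section{The lower bound}\label{s4}

\subsection{The tree of scales}
Consider the binary tree with vertices $v=(k,j)$, where $0\le j<2^k$. The children of $(k,j)$ are $(k+1,2j)$ and $(k+1,2j+1)$, and the root is $o=(0,0)$. Put $|v|=k$ and $z_v=(j+i)2^{-k}$. The segments joining parents to children lie in $Q=[0,1]\times(0,1]$.

Let $F$ be univalent on $\HH$. The \defin{size} of $v$ is $d_v=2^{-|v|}|F'(z_v)|$. If $v$ lies $\ell$ levels below $u$, we write $[u,v]$ for the set of vertices on the path from $u$ to $v$, and put
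\[
\Delta(u,v)=\log F'(z_v)-\log F'(z_u)-\ell\log2 .
\]
Then $\Delta$ is additive along paths, $\re\Delta(u,v)=\log(d_v/d_u)$ and $|\Delta(u,v)|\le C\ell$. The image under $F$ of the polygonal path from $z_u$ to $z_v$ has length at most $C\sum_{x\in[u,v]}d_x$. An affine change of variable identifies the subtree below $u$ with the whole tree, so in the two lemmas below we may assume $u=o$.

Suppose that $F$ is the lift of some $\varphi\in S_2$. By \eqref{lift}, $F$ omits the half-plane $\{\im z<-1/4\}$, so Koebe's theorem gives $d_v\le C$, while $d_o\ge c$. We fix an absolute constant $A\ge1$ such that $d_v\le Ad_o$ for all such lifts and all $v$, and such that $d_v\ge d_u/A$ for every univalent $F$ whenever $v$ is a child of $u$.

\subsection{Two kinds of paths}
Paths with a short image can be compared with the extremal problem in $S_2$.

\begin{lemma}\label{short}
Let $F$ be univalent on $\HH$, let $u$ be a vertex, and let $m\ge0$ and $L\ge1$. Let $V$ be the set of vertices $v$, $m$ levels below $u$, with $\sum_{x\in[u,v]}d_x\le Ld_u$. Then
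\[
\sum_{v\in V}|e^{t\Delta(u,v)}|\le e^{C\tau L}Z_m .
\]
\end{lemma}

\begin{proof}
Take $u=o$ and normalize $F(3i)=0$ and $d_o=1$. Let $\sigma$ be a fixed Riemann map of the quadrant $\Omega=\{\re z>-1,\ \im z>0\}$ onto $\D$ with $\sigma(3i)=0$. It extends to an injective holomorphic function without zeros near $\overline Q$, and it maps $[0,1]$ into the unit circle.

Put $b=F(-2+i)$. The disc $D(-2+i,1)$ misses $\Omega$, and $D(3i,1)$ misses $Q$. By Koebe's theorems,
\[
|F-b|\ge c\ \text{ on }\Omega,\qquad|F|\ge c\ \text{ on }Q,\qquad c\le|b|\le C .
\]
Define $g\in S$ by $g\circ\sigma=\alpha F/(F-b)$, where $\alpha$ is the normalizing constant. Then $|\alpha|\le C$, hence $|g|\le C$. A direct computation gives
\[
(\Lambda_g\circ\sigma-\log F')'=\frac{\sigma'}{\sigma}-\frac{\sigma''}{\sigma'}-\frac{F'}{F}-\frac{F'}{F-b},
\]
which has modulus at most $C(1+|F'|)$ on $Q$. We integrate along the polygonal path from $i$ to $z_v$, and use $|\Lambda_g(\sigma(i))|\le C$. For $v\in V$ this gives
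\[
\bigl|\Delta(o,v)+m\log2-\Lambda_g(\sigma(z_v))\bigr|\le CL .
\]

The points $\sigma(z_v)$ with $|v|=m$ are $c2^{-m}$-separated, and their distance from the unit circle is comparable to $2^{-m}$. So each of them is within bounded hyperbolic distance of an arc of length comparable to $2^{-m}$ on the circle of radius $r_m=e^{-2\pi2^{-m}}$, and these arcs have bounded overlap. By distortion,
\begin{equation}\label{sample}
2^{-m}\sum_{|v|=m}|e^{t\Lambda_g(\sigma(z_v))}|\le e^{C\tau}M_t(r_m,g).
\end{equation}
Finally, $g_q\in S_2$ for an absolute integer $q$. By \eqref{sym} and distortion, $M_t(r_m,g)\le e^{C\tau}J_m$. Combining the three estimates proves the lemma.
\end{proof}

Paths along which the size decreases slowly are few, and they do not rotate much.

\begin{lemma}\label{slow}
Let $F$ be univalent on $\HH$, let $u$ be a vertex, and let $\ell\ge1$. Let $V$ be the set of vertices $v$, $\ell$ levels below $u$, such that $d_x\le Ad_u$ on $[u,v]$ and $d_v\ge d_u/(A\ell^2)$. Then
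\[
\sum_{v\in V}|e^{t\Delta(u,v)}|\le\eta(\ell):=\exp\bigl(C_0\tau\sqrt{\ell\log(\ell+1)}\bigr),
\]
where $C_0$ is an absolute constant.
\end{lemma}

\begin{proof}
Take $u=o$ and $d_o=1$. For $v\in V$ we have $|F(z_v)-F(i)|\le C\ell$. The discs $D(z_v,2^{-\ell}/4)$ are disjoint, and the image of each contains a disc of radius $c\ell^{-2}$ about $F(z_v)$. Comparing areas gives $\#V\le C\ell^6$. Also $|\re\Delta(o,v)|\le C\log(\ell+1)$.

It remains to bound $\im\Delta(o,v)$. Let $\chi(\zeta)=i(1+\zeta)/(1-\zeta)$ and
\[
f=\frac{F\circ\chi-F(i)}{(F\circ\chi)'(0)}\in S .
\]
Put $\zeta=\chi^{-1}(z_v)$ and $r=|\zeta|$. Then $r\ge1/3$, and the number $R$ in \eqref{gru} equals $\ell\log2+O(1)$. Let $a=\log(f(\zeta)/\zeta)$. Since $\log(\chi'(\zeta)/\chi'(0))$ is bounded on $\chi^{-1}(Q)$,
\[
a+\Lambda_f(\zeta)=\log f'(\zeta)=\Delta(o,v)+R+O(1).
\]
From $|f(\zeta)|\le C\ell$ we get $\re a\le C\log(\ell+1)$. Hence both $-a-\log(1-r^2)$ and $\Lambda_f(\zeta)$ have real part at least $R-C\log(\ell+1)$. By \eqref{gru} both have modulus at most $R$. By \eqref{elem} their imaginary parts are $O(\sqrt{\ell\log(\ell+1)})$, and so is $\im\Delta(o,v)$.
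\end{proof}

\subsection{Cutting a path at its records}
We now split an arbitrary path into pieces of these two kinds. The device is that of ladder times for a random walk, read from the end of the path. For $s>0$ and $j\ge0$ let
\[
E_s(j)=\sum_{\ell>j}\eta(\ell)\,2^{-s\ell}.
\]

\begin{proposition}\label{renewal}
There is an absolute constant $C_1$ with the following property. Let $s>0$, let $p\ge2$ and $n\ge1$ be integers, and suppose that
\[
\kappa_s:=E_s(p-1)+e^{C_1\tau p}\sum_{m=0}^n2^{-sm}Z_m\,E_s(n-m)<1 .
\]
Then $P\le s$.
\end{proposition}

\begin{proof}
Let $F$ be the lift of some $\varphi\in S_2$. Give the path $[u,v]$ the weight
\[
\omega(u,v)=|e^{t\Delta(u,v)}|\,2^{-s(|v|-|u|)},
\]
which is multiplicative under concatenation. Say that $u$ \emph{dominates} $v$ if $v$ is $u$ or a descendant of $u$, and $d_x\le d_u$ for all $x\in[u,v]$. Put
\[
W_N=\sup_u\sum\bigl\{\omega(u,v):u\text{ dominates }v,\ |v|-|u|\le N\bigr\}.
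\]
This is finite because $|\Delta(u,v)|\le CN$ in the sum. We claim that it is bounded in $N$.

Fix $u$, and let $u=x_0,\dots,x_k=v$ be a path occurring in the sum. Call an index $j$ a \emph{record} if $x_j$ dominates $v$. Both $0$ and $k$ are records. There are three cases.

\emph{Case 1: $d_{x_j}\ge d_u/j^2$ for some $j\ge p$.} Choose $\ell\in[j,k]$ maximizing $d_{x_\ell}$. Then $\ell$ is a record, $\ell\ge p$ and $d_{x_\ell}\ge d_u/\ell^2$. We split the path at $x_\ell$ and apply Lemma \ref{slow} to the first part. The total weight of these paths is at most $E_s(p-1)W_N$.

If Case 1 does not occur, then $\sum_jd_{x_j}\le(p+1)d_u$. So Lemma \ref{short} applies to every initial part of the path, with $L=p+1$. We choose $C_1$ so that the factor in that lemma is at most $e^{C_1\tau p}$.

\emph{Case 2: Case 1 fails and $k\le n$.} The total weight of these paths is at most
\[
G:=e^{C_1\tau p}\sum_{m=0}^n2^{-sm}Z_m .
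\]

\emph{Case 3: Case 1 fails and $k>n$.} Let $m$ be the last record with $m\le n$, and let $m+\ell$ be the next record, so that $\ell>n-m$. This next record is the first index in $[m+1,k]$ at which the size is maximal. Therefore
\[
d_{x_{m+\ell}}\ge d_{x_{m+1}}\ge d_{x_m}/A,
\]
and all sizes on $[x_m,x_{m+\ell}]$ are at most $d_{x_m}$. We split the path at $x_m$ and $x_{m+\ell}$. Lemma \ref{short} applies to the first part and Lemma \ref{slow} to the second, while $x_{m+\ell}$ dominates $v$. The total weight of these paths is at most
\[
e^{C_1\tau p}\sum_{m=0}^n2^{-sm}Z_m\,E_s(n-m)\,W_N .
\]

Adding the three cases gives $W_N\le G+\kappa_sW_N$. Hence $W_N\le W:=G/(1-\kappa_s)$ for all $N$, as claimed.

Now let $v$ be any vertex, and let $x$ be a vertex of maximal size on $[o,v]$. Then $x$ dominates $v$. Moreover $d_x\ge d_o$ and all sizes are at most $Ad_o$, so Lemma \ref{slow} applies to $[o,x]$ unless $x=o$. Thus
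\[
\sum_v\omega(o,v)\le(1+E_s(0))\,W<\infty .
\]
On the other hand, distortion gives
\[
\sum_{|v|=k}\omega(o,v)\ge e^{-C\tau}\,2^{k(1-\re t-s)}\,m_t(2^{-k},F).
\]
Therefore $\beta_\varphi(t)+1-\re t\le s$. Taking the supremum over $\varphi\in S_2$ finishes the proof.
\end{proof}

\begin{corollary}\label{lower}
From an integer $\tau\ge1$ and a rational $\varepsilon>0$ one can compute a rational $c(\tau,\varepsilon)>0$ with the following property. If $1+|t|\le\tau$ and $P\ge\varepsilon$, then $Y_n\ge c(\tau,\varepsilon)$ for all $n\ge1$.
\end{corollary}

\begin{proof}
Since $\eta$ is explicit and subexponential, $\sum_jE_\varepsilon(j)$ converges, with computable bounds on its tails. Choose $p\ge2$ with $E_\varepsilon(p-1)\le1/2$, and put $H=e^{C_1\tau p}$.

By Proposition \ref{renewal}, $\kappa_s\ge1$ for $0<s<P$. By continuity $\kappa_P\ge1$. As $E_P\le E_\varepsilon$, this gives
\[
\sum_{j=0}^nY_{n-j}E_\varepsilon(j)\ge\frac1{2H}.
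\]
By Proposition \ref{upper} and \eqref{step}, all the $Y_m$ are at most $e^{C\tau}$. So we can compute $j_0$, independent of $n$, such that the terms with $j>j_0$ contribute at most $1/(4H)$. Then some $j\le\min(j_0,n)$ satisfies
\[
Y_{n-j}\ge\frac1{4H(j_0+1)E_\varepsilon(0)} .
\]
By \eqref{step}, $Y_n\ge e^{-C\tau j_0}Y_{n-j}$.
\end{proof}

\section{Computing the spectrum, and applications}\label{s5}

\subsection{The exact order of growth}

\begin{theorem}\label{main}
For every $t\in\C$ there is $c_t>0$ such that
\[
c_t\,(1-r)^{-B(t)}\le I_t(r)\le e^{C\tau}(1-r)^{-B(t)}\qquad(1/2\le r<1).
\]
\end{theorem}

\begin{proof}
By distortion it is enough to bound $Y_n$. The upper bound is Proposition \ref{upper}. By Lemma \ref{lake}, $P\ge0$, and $Y_n=Z_n\ge e^{-C\tau}$ if $P=0$. If $P>0$, apply Corollary \ref{lower} with a rational $\varepsilon\in(0,P]$.
\end{proof}

This gives a rate for the fractal approximation.

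\begin{corollary}
For every $t\in\C$ there is $C_t$ such that the snowflake $\varphi_*$ of Proposition \ref{upper}, built from an extremal map at scale $2^{-n}$, satisfies $\beta_{\varphi_*}(t)\ge B(t)-C_t/n$.
\end{corollary}

\begin{proof}
By Theorem \ref{main}, $\log_2J_n-nB(t)$ is bounded below.
\end{proof}

\subsection{The algorithm}

\begin{theorem}\label{comp}
The function $B$ is computable on $\C$.
\end{theorem}

\begin{proof}
Given $t$ and a rational $\varepsilon>0$, find an integer $\tau\ge1+|t|$. If $P\ge\varepsilon$, then $Y_n\ge c(\tau,\varepsilon)$ by Corollary \ref{lower}. If $P<\varepsilon$, then $Y_n\ge e^{-C\tau}2^{-\varepsilon n}$ by Lemma \ref{lake}. In both cases $Y_n\le e^{C\tau}$. So we can compute an integer $D=D(\tau,\varepsilon)$ such that
\[
\Bigl|B(t)-\frac{\log_2J_n}{n}\Bigr|\le\varepsilon+\frac Dn\qquad(n\ge1).
\]
Take $n\ge D/\varepsilon$ and compute $(\log_2J_n)/n$ to within $\varepsilon$, using Proposition \ref{Jcomp}. The result differs from $B(t)$ by at most $3\varepsilon$.
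\end{proof}

\begin{remark}
The algorithm never has to decide whether $P\ge\varepsilon$, since the error bound covers both cases. By Makarov's formula quoted in the introduction, the spectrum of the whole class $S$ is also computable on the real line.
\end{remark}

\subsection{The coefficient problem}
The passage from integral means to coefficients by a small perturbation is known (see \cite{CJ92,MP97}). We give a short version which loses only a constant factor.

\begin{theorem}\label{coef}
For all $n\ge2$, both $\max_{S_2}|a_n|$ and $\sup_\Sigma|b_n|$ lie between $c\,n^{\gamma-1}$ and $C\,n^{\gamma-1}$.
\end{theorem}

\begin{proof}
\emph{Upper bounds.} For $\varphi\in S_2$, Cauchy's formula on $|w|=1-1/n$ and Theorem \ref{main} give $n|a_n|\le CI_1(1-1/n)\le Cn^\gamma$.

For $\psi\in\Sigma$, let $\sigma$ be a fixed Riemann map of $\{1<|\zeta|<4,\ |\arg\zeta|<3\pi/4\}$ onto $\D$ with $\sigma(2)=0$. Recall that $|\psi(\zeta)-b_0|\le2|\zeta|$ and $|\psi'(2)|\ge3/4$. So an affine normalization of $\psi\circ\sigma^{-1}$ is a function $g\in S$ with $|g|\le C$. The argument for \eqref{sample} bounds the integral of $|\psi'|$ over the right half of the circle $|\zeta|=1+1/n$ by $CM_1(1-1/n,g)$. This is at most $Cn^\gamma$ by \eqref{sym} and Theorem \ref{main}. The left half is treated in the same way, and Cauchy's formula gives $n|b_n|\le Cn^\gamma$.

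\emph{Lower bounds.} Let $K$ be a large absolute constant, fixed below, and let $n\ge4K$ and $\rho=1-K/n$. By Theorem \ref{main} and \eqref{sym} with $q=2$, there is $\varphi\in S$ with $|\varphi|\le\sqrt2$ and $M_1(\rho,\varphi)\ge c(n/K)^\gamma$. Put $g(\theta)=\varphi'(\rho e^{i\theta})$, and write $\|\cdot\|$ for the normalized $L^1$ norm on the circle. Then $\|g\|\ge c(n/K)^\gamma$, and $\|g'\|\le Cn\|g\|/K$ by distortion.

Let $V$ be a Jackson kernel: an even nonnegative trigonometric polynomial of degree at most $n-2$, with mean $1$ and $\int_{-\pi}^\pi|\theta|V(\theta)\,d\theta\le C/n$. Then $\|g-V*g\|\le C\|g\|/K$, and we fix $K$ so that this is at most $\|g\|/2$. Choose a function $\xi$ with $|\xi|=1$ and $\xi\cdot(V*g)=|V*g|$, and put $h=V*\xi$. Then $|h|\le1$, and the mean of $gh$ is $\|V*g\|\ge\|g\|/2$.

The formula $U(e^{i\theta})=e^{in\theta}h(\theta)/n$ defines a polynomial of degree less than $2n$ with $U(0)=U'(0)=0$. On $\overline\D$ we have $|U|\le1/n$, and $|U'|\le2$ by Bernstein's inequality. For $|\lambda|\le1/4$ the map $w+\lambda U(w)$ is therefore univalent on $\D$, with modulus at most $1+1/(4n)<1/\rho$. Since $\sqrt2/\rho\le2$, we get
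\[
\varphi^\lambda(w):=\rho^{-1}\varphi\bigl(\rho(w+\lambda U(w))\bigr)\in S_2 .
\]
The $n$-th coefficient of $\varphi^\lambda$ is holomorphic in $\lambda$. Its derivative at $\lambda=0$ is the mean of $gh$ divided by $n$. By Cauchy's estimate, some $\lambda$ with $|\lambda|=1/4$ gives $|a_n|\ge\|g\|/(8n)\ge c\,n^{\gamma-1}$.

For $\Sigma$, repeat the argument with $g(\theta)=(\varphi'/\varphi^2)(\rho e^{i\theta})$, which satisfies the same two estimates, and use the functions $1/\varphi^\lambda(1/\zeta)\in\Sigma$. The derivative of their coefficient $b_n$ at $\lambda=0$ is $-\rho^2/n$ times the mean of $gh$.

The finitely many $n<4K$ are covered by $w+w^n/n$ and $\zeta+\zeta^{-n}/n$.
\end{proof}

\begin{thebibliography}{BGRY20}

\bibitem[BS05]{BS05} D. Beliaev, S. Smirnov. \emph{Harmonic measure on fractal sets}. European Congress of Mathematics, Eur. Math. Soc., Z\"urich (2005), 41--59.

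\bibitem[BS10]{BS10} D. Beliaev, S. Smirnov. \emph{Random conformal snowflakes}. Ann. of Math. 172 (2010), 597--615.

\bibitem[Bin97]{Bin97} I. Binder. \emph{Rotational spectrum of planar domains}. PhD thesis, California Institute of Technology (1997).

\bibitem[BGRY20]{BGRY20} I. Binder, A. Glucksam, C. Rojas, M. Yampolsky. \emph{Computability in harmonic analysis}. arXiv:2011.10010 (2020).

\bibitem[CJ92]{CJ92} L. Carleson, P. W. Jones. \emph{On coefficient problems for univalent functions and conformal dimension}. Duke Math. J. 66 (1992), 169--206.

\bibitem[Dur83]{Dur83} P. L. Duren. \emph{Univalent Functions}. Springer (1983).

\bibitem[GHR11]{GHR11} S. Galatolo, M. Hoyrup, C. Rojas. \emph{Dynamics and abstract computability: computing invariant measures}. Discrete Contin. Dyn. Syst. 29 (2011), 193--212. Section numbers refer to arXiv:0903.2385.

\bibitem[HS05]{HS05} H. Hedenmalm, S. Shimorin. \emph{Weighted Bergman spaces and the integral means spectrum of conformal mappings}. Duke Math. J. 127 (2005), 341--393.

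\bibitem[Kra96]{Kra96} Ph. Kraetzer. \emph{Experimental bounds for the universal integral means spectrum of conformal maps}. Complex Variables Theory Appl. 31 (1996), 305--309.

\bibitem[Mak98]{Mak98} N. G. Makarov. \emph{Fine structure of harmonic measure}. Algebra i Analiz 10 (1998), 1--62; St. Petersburg Math. J. 10 (1999), 217--268.

\bibitem[MP97]{MP97} N. G. Makarov, Ch. Pommerenke. \emph{On coefficients, boundary size and H\"older domains}. Ann. Acad. Sci. Fenn. Math. 22 (1997), 305--312.

\bibitem[Pom92]{Pom92} Ch. Pommerenke. \emph{Boundary Behaviour of Conformal Maps}. Springer (1992).

\bibitem[UB26]{UB26} \emph{Universal bounds for harmonic measure in planar domains}. Preprint, arXiv:2612.29067 (2026).

\end{thebibliography}
\end{document}
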